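\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Der}{\mathrm{D}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\TV}{\operatorname{TV}}

\title[A stable singularity that is not a shock]{Shock formation in 1D conservation laws is not generic:\\ stable blowup of the total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a system of six conservation laws in one dimension that is strictly hyperbolic, is genuinely nonlinear in every field, and has a strictly convex entropy on a convex state space. For an open set of smooth data, its first singularity is not a shock. The solution stays bounded, all six characteristic families blow up at one point, and the total variation diverges logarithmically. This disproves, for general systems, the conjecture that first singularities are typically shocks. It also shows that a convex entropy does not prevent finite-time blowup of the total variation, and that the vanishing viscosity limit need not be uniform up to the first singular time. The proof builds a pair of pulses that reproduces itself at a smaller scale.
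\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the first singularity of a classical solution to a system of conservation laws in one space dimension,
\begin{equation}\label{eq:main}
\partial_t\psi+\partial_x f(\psi)=0,\qquad \psi(0,\cdot)=\mathring\psi .
\end{equation}
The unknown $\psi$ has $N$ components, and we write $A\coloneqq\Der f$.

The familiar way for a bounded solution to break down is shock formation. One family of characteristics focuses and one component of $\partial_x\psi$ diverges. The solution reaches the singular time as a continuous function with a cubic cusp. Anderson, Chaturvedi, and Graham \cite{ACG1} proved that this scenario is stable near nondegenerate simple waves of any amplitude. Assuming it, they obtained the sharp rate $\nu^{1/4}$ and a universal profile for the vanishing viscosity limit up to the singular time \cite{ACG2}. Both papers conjecture that the scenario is generic, and leave this open.

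A second problem concerns the total variation. It stays bounded when it is initially small \cite{Glimm}. For large data it can blow up in finite time \cite{Jenssen,BaiJen}, but the known examples are not entropy solutions of a system with a strictly convex entropy. Whether such an example exists is one of the open problems in Bressan's survey \cite{Bressan}. We address the two problems together.
\begin{quote}
\textit{Suppose a system is strictly hyperbolic, genuinely nonlinear, and has a convex entropy. Must a typical bounded solution first break down through a shock? Must its variation at least remain finite?}
\end{quote}
Both answers are negative.

\begin{theorem}\label{thm:informal}
There is such a system, and an open set of smooth data, for which the solution remains bounded while its total variation becomes infinite at the first singular time.
\end{theorem}

\noindent
The precise statements are Theorem~\ref{thm:main} and Corollaries~\ref{cor:generic}--\ref{cor:viscous}.

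\subsection{Setup}
We impose all of the usual structural conditions.
\begin{enumerate}[label=(H\arabic*)]
\item\label{h1} The state space $\V\subset\R^N$ is open, bounded, and convex, and $f$ is smooth near $\overline\V$.
\item\label{h2} On $\overline\V$, the matrix $A$ has $N$ distinct real eigenvalues $\lambda_I$. We write $l^I$ and $r_I$ for unit left and right eigenvectors.
\item\label{h3} Every field is genuinely nonlinear: $\Der\lambda_I\cdot r_I\neq0$ on $\overline\V$.
\item\label{h4} There is a smooth entropy-flux pair whose entropy $\eta$ satisfies $\Der^2\eta>0$ on $\overline\V$.
\end{enumerate}
The papers \cite{ACG1,ACG2} take the state space to be $\R^N$, although their analysis only involves states near the range of the solution. Our $\V$ is a convex polytope, and we do not claim that \ref{h2}--\ref{h4} extend to all of $\R^N$.

\subsection{Self-replication}
Our solution consists of infinitely many generations. Each begins with two pulses about to cross. Their crossing starts a chain of interactions that ends with two new pulses, of the same amplitude and nearly the same shape but much narrower, again about to cross. The durations of the generations are summable, and each leaves a fixed amount of variation behind.

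The entropy is the main obstacle. It makes all couplings reciprocal, so a wave that creates another wave is itself disturbed. The disturbance is small only when the parent is much heavier than the child, as measured by $\Der^2\eta$. This cannot hold all the way around a cycle if the weights are fixed. We therefore let two of the waves be tracers carried by compressible media. A tracer is light where its medium is dilute and heavy where it is dense, and it exerts no pressure when the medium is compressed.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There exist a system \eqref{eq:main} with $N=6$ satisfying \textup{\ref{h1}--\ref{h4}}, a smooth datum $\psi_\circ$ that is constant outside a compact set, and $\varepsilon_*>0$ with the following property. Let $\mathring\psi$ be smooth with $\|\mathring\psi-\psi_\circ\|_{C^3(\R)}\le\varepsilon_*$. Then there is a point $(t_*,x_*)$ with $t_*>0$ such that the solution $\psi$ is smooth on $([0,t_*]\times\R)\setminus\{(t_*,x_*)\}$ and takes values in a compact subset of $\V$. Moreover:
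\begin{enumerate}[label=\textup{(\roman*)}]
\item Near $(t_*,x_*)$ we have $|\partial_x\psi|\le C(t_*-t+|x-x_*|)^{-1}$, and
\[
\limsup_{t\uparrow t_*}\,(t_*-t)\,\|l^I(\psi)\,\partial_x\psi(t,\cdot)\|_{L^\infty}>0\quad\text{for each } I=1,\dots,6.
\]
\item $\TV\big(\psi(t,\cdot);[x_*-1,x_*+1]\big)\asymp\log\frac1{t_*-t}$ as $t\uparrow t_*$.
\item $\psi(t_*,\cdot)$ has neither a left limit nor a right limit at $x_*$.
\end{enumerate}
\end{theorem}

In the corollaries, the system and data are those of the theorem. The first concerns the genericity conjecture.

\begin{corollary}\label{cor:generic}
On an open set of smooth data, the first singularity does not form in a single characteristic family, and the formation expansion \textup{(H6)} of \cite{ACG2} fails.
\end{corollary}

Next, no choice of weak solution avoids the blowup.

\begin{corollary}\label{cor:BV}
No entropy solution with data $\mathring\psi$ and values in $\overline\V$ belongs to $L^\infty([0,t_*];BV_{\mathrm{loc}})$.
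\end{corollary}

Finally, the uniform convergence proved in \cite{ACG2} depends essentially on its hypothesis about the inviscid solution.

\begin{corollary}\label{cor:viscous}
There is $c>0$ such that $\|\psi^{(\nu)}-\psi\|_{L^\infty([0,t_*]\times\R)}\ge c$ for every $\nu>0$ and every classical solution $\psi^{(\nu)}$ on $[0,t_*]\times\R$ of a viscous regularization of \eqref{eq:main}.
\end{corollary}

Our system is designed for the purpose, and we have not tried to minimize $N$. The result shows that genericity of shocks and bounds on the variation cannot be deduced from \ref{h1}--\ref{h4}. It does not decide either question for the Euler equations or for $2\times2$ systems.

\subsection{Related work}

\subsubsection{Shock formation and genericity}
Gradient blowup was established by Lax \cite{Lax} for $2\times2$ systems and by John \cite{John} for larger systems with small data. Shocks issuing from nondegenerate blowup points are constructed in \cite{DingYin,YinZhu}, and viscous approximations near such points are studied in \cite{CG,ACG2,BCS,WYZ}. Schaeffer \cite{Schaeffer} proved that generic solutions of convex scalar laws are piecewise smooth. Caravenna and Spinolo \cite{CarSpi} showed that this fails for systems, by producing infinitely many shocks in a robust way. In our example no shock appears up to the time of breakdown.

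\subsubsection{Growth of the variation}
Joly, M\'etivier, and Rauch \cite{JMR} showed that resonance can amplify the variation by an arbitrarily large factor. Finite-time blowup of the amplitude or the variation was found in $3\times3$ systems by Young \cite{Young}, Jenssen \cite{Jenssen}, Baiti and Jenssen \cite{BaiJen}, and Jenssen and Young \cite{JenYou}. For the $p$-system, Bressan, Chen, and Zhang \cite{BCZ} obtained blowup for front tracking approximations. Krupa \cite{Krupa} obtained it for weak solutions that satisfy the Liu condition but not the entropy inequality. To our knowledge, Theorem~\ref{thm:main} is the first example of blowup of the variation for entropy solutions under \ref{h1}--\ref{h4}.

\subsubsection{Methods}
The strategy of designing an equation whose solutions build smaller copies of themselves comes from Tao's work on an averaged Navier--Stokes equation \cite{Tao}. We obtain the entropy by deriving the flux from a potential, following Godunov \cite{Godunov}. Mass coordinates and the diagonalization of derivatives along characteristics are classical \cite{Dafermos,John}.

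\subsection{Organization}
Section~\ref{sec:overview} outlines the proof and records the facts we need about classical solutions. Section~\ref{sec:system} defines the system and verifies \ref{h1}--\ref{h4}. Section~\ref{sec:generation} follows one generation in a limiting model. Section~\ref{sec:closure} passes to the true system and iterates.

\section{Proof overview}\label{sec:overview}

\subsection{Notation}
The $C^n$ norm is the largest sup norm of the derivatives of order at most $n$. We choose parameters in the order
\begin{equation}\label{eq:order}
S\gg1,\quad \mu\ll1,\quad \delta\ll1,\quad r\ll1,\quad M\gg1,\quad R\gg1,\quad \kappa,\varepsilon\ll1,
\end{equation}
each depending on its predecessors. The symbol $o(1)$ refers to $M\to\infty$. Constants in $O(\cdot)$ are independent of $M$ and of the data. In expressions $O(r)$ they are also independent of $r$, and in $O(1/S)$ they are absolute.

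\subsection{The cycle}
There are two \emph{signals} $p_1,p_2$, with speeds near $-1$ and $1$ and entropy weight $W=M^{1/4}$. There are two \emph{media} of densities $b_\pm$, which at rest have density $M$ and velocity $\pm S$. Each medium carries a \emph{tracer} $y_\pm$, which has weight $b_\pm$ and drifts through the medium at unit speed in the mass coordinate. A generation has four steps.
\begin{enumerate}
\item \emph{Crossing.} Two tracer pulses cross and emit signals. Since $M\gg W$, the tracers are barely disturbed.
\item \emph{Dilution.} When $p$ passes through a prescribed patch of size $r$, the velocity of a medium changes and opens a hole of density about $1$.
\item \emph{Writing.} The signals create a tracer pulse in the hole. Since $W\gg1$, the signals are barely disturbed. They are nearly affine on the patch, so the new pulse has a standard shape whatever errors the old ones had.
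\item \emph{Compression.} The new pulse drifts into the dense medium and narrows by the factor $M$. It then meets a second pulse made in the same way.
\end{enumerate}
The dilution also reacts on the signals, but only through the pressure of the medium, which is of order $\kappa^2$.

\subsection{Closure}
We first take $\kappa=0$ and start from an exact rest state outside the pulses. In this case each step is close to an explicit linear computation. Passing to $\kappa>0$ and to an open set of data raises two difficulties. Errors in the rest state must not accumulate, and the iteration must not lose derivatives. For the first, we place each generation where the rest state arrives along characteristics that miss every coupling. For the second, we use part (iii) of the next lemma.

\begin{lemma}\label{lem:classical}
Let $A$ be smooth, with real simple eigenvalues in $(-V,V)$. Let $z$ be a $C^1$ solution of $\partial_tz+A(z)\partial_xz=0$ on a compact trapezoid $\{0\le t\le T,\ x'+Vt\le x\le x''-Vt\}$.
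\begin{enumerate}[label=\textup{(\roman*)}]
\item The data determine $z$. If they are $C^n$, then so is $z$, with a bound depending on $A$, the range and $C^1$ norm of $z$, and the $C^n$ norm of the data.
\item Suppose $z\in C^2$. If $A_j\to A$ in $C^\infty_{\mathrm{loc}}$ and the data converge in $C^2$, then for large $j$ the solutions exist on the trapezoid, and they converge to $z$ in $C^2$.
\item Suppose $z$ is smooth. Along any $I$-characteristic, $\zeta_I\coloneqq l^I\partial_x^3z$ satisfies $|\zeta_I(t)|\le C(1+|\zeta_I(0)|)$. Here $C$ depends only on $A$, $T$, and the range and $C^2$ norm of $z$, and is uniform under small smooth changes of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i), and part (ii) with convergence in $C^1$, belong to the classical theory \cite{LiYu}. The quantities $\varpi_J\coloneqq l^J\partial_x^2z$ solve linear integral equations along characteristics whose coefficients and sources are smooth functions of $(z,\partial_xz)$. These converge uniformly in (ii), hence so do the $\varpi_J$.

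For (iii), let $L_I\coloneqq\partial_t+\lambda_I\partial_x$, and let $O(1)$ denote terms controlled by $\|z\|_{C^2}$. Differentiating the equation gives
\[
L_I\zeta_I=\sum_J m_{IJ}(z,\partial_xz)\zeta_J+O(1),\qquad L_J\varpi_J=O(1).
\]
Since $\partial_x\varpi_J=\zeta_J+O(1)$, we get $L_I\varpi_J=(\lambda_I-\lambda_J)\zeta_J+O(1)$. Therefore
\[
\tilde\zeta\coloneqq\zeta_I-\sum_{J\ne I}\frac{m_{IJ}\varpi_J}{\lambda_I-\lambda_J}
\]
satisfies $|L_I\tilde\zeta|\le C(1+|\tilde\zeta|)$, and we conclude by Gr\"onwall's inequality.
\end{proof}

\section{The system}\label{sec:system}

\subsection{Profiles}
Fix a smooth even function $k$ supported in $[-1,1]$, with $k(0)=1$ and $k'<0$ on $(0,1)$. Set
\[
K_-(s)\coloneqq k(s+2),\qquad K_+(s)\coloneqq k(s+2)+k(s+22).
\]
Fix smooth nondecreasing functions $\chi,\omega,\Theta$ with these properties:
\begin{itemize}
\item $\chi=0$ on $(-\infty,\frac18]$ and $\chi=1$ on $[\frac3{16},\infty)$;
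\item $\omega=0$ on $(-\infty,\frac12]$ and $\omega>0$ on $(\frac12,\infty)$;
\item $\Theta=0$ on $(-\infty,\frac14]$ and $\Theta'''>0$ on $(\frac14,\infty)$.
\end{itemize}
With $F\coloneqq\omega\circ k$, define
\begin{equation}\label{eq:P}
P_\rho(X)\coloneqq\partial_X\int_\R F(X-\theta)\,F\Big(\frac{X+\theta}{\rho}\Big)\,d\theta .
\end{equation}
A convolution of even unimodal functions is even and unimodal. So $P_\rho$ is odd, nonnegative on $X\le0$, and supported in $|X|\le(1+\rho)/2$.

Fix a regular value $\alpha_+\in(0,\max P_1)$ of $P_1$. Let $\xi(\rho)$ be the least positive root of $P_\rho(-\xi)=\alpha_+$, and let $\sigma(\rho)\coloneqq-P_\rho'(-\xi(\rho))$. For $\rho$ near $1$, both are smooth and positive. Fix $\bar\rho\le\frac1{100}$ such that they stay within one percent of their values at $\rho=1$ when $|\rho-1|\le\bar\rho$. Finally, put
\[
\alpha_-\coloneqq\alpha_++\frac{10\,\sigma(1)}S,\quad W\coloneqq M^{1/4},\quad g\coloneqq M^{-1/8},\quad \gamma\coloneqq\frac{2(S-1)}{(S+1)M},\quad V\coloneqq S+4 .
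\]

\subsection{The flux}
The conserved variables are $\psi=(p_1,p_2,a_+,a_-,b_+,b_-)$. We set $y_\pm\coloneqq a_\pm/b_\pm$ and usually work with $z\coloneqq(p,y,b)$. The state space is the polytope
\begin{equation}\label{eq:V}
\V\coloneqq\Big\{|p_i|<\bar p,\ \ |a_\pm|<Sb_\pm,\ \ \tfrac12<b_\pm<M^3,\ \ b_++b_->\tfrac M2,\ \ a_\pm<4b_\mp\Big\}.
\end{equation}
The constant $\bar p=\bar p(S)$ is fixed in the proof of Lemma~\ref{lem:cross}. The last two conditions in \eqref{eq:V} give
\begin{equation}\label{eq:dense}
y_+\ge\tfrac18\ \text{ and }\ y_-\ge\tfrac18\quad\Longrightarrow\quad b_\pm\ge M/66\qquad\text{on }\overline\V .
\end{equation}

\emph{Crossing terms.} With $\Lambda=\Lambda(S)$ large, let
\[
\Gamma\coloneqq S(p_1-p_2)\,\omega(y_+)\omega(y_-)+\Lambda\,\Theta(y_+)\Theta(y_-),\qquad \Psi\coloneqq\sqrt M\,\chi(y_+)\chi(y_-).
\]
The first term of $\Gamma$ emits the signals. The second term and $\Psi$ serve only to secure \ref{h2} and \ref{h3}.

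\emph{Writing terms.} Introduce the patch coordinates
\[
q^+\coloneqq r^{-1}(p_1-\alpha_+,\,p_2-\alpha_+),\qquad q^-\coloneqq r^{-1}(p_2-\alpha_-,\,p_1-\alpha_-).
\]
Let $H$ be a smooth bump that rises from $0$ to $1$ on $[500-\delta,500]$ and falls back to $0$ on $[530,530+\delta]$. Set
\[
\Phi_\pm\coloneqq\tfrac12S(S+2)\,H(q_1^\pm)\,K_\pm(-200-q_2^\pm).
\]

\emph{Dilution terms.} Let $\beta(q)\coloneqq\beta_1(q_1)\beta_2(q_2)$. Both factors are smooth bumps that rise from $0$ to $1$ on $[0,M^{-2}]$. The factor $\beta_1$ falls back to $0$ on $[2000,3000]$, and $\beta_2$ does so on $[2000\gamma,3000\gamma]$. The velocities of the media are
\[
v_\pm\coloneqq\pm S+\big(\pm1+g\alpha_\pm\pm\gamma\mp S\big)\,\beta(q^\pm)\,\big(1-\chi(2y_\mp)\big).
\]
For small $r$, the four functions $\Phi_\pm$ and $\beta(q^\pm)$ of $p$ have disjoint supports.

Now let $c_1=-1$, $c_2=1$, and define
\begin{gather*}
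h_+\coloneqq v_+b_++\tfrac\kappa2b_+^2,\qquad h_-\coloneqq v_-b_--\Psi+\tfrac\kappa2b_-^2,\\
G\coloneqq W\sum_{i=1,2}\Big(\frac{c_ip_i^2}2+\frac{gp_i^3}6\Big)+\sum_\pm\Big(\pm\frac{y_\pm^2}2+\frac{gy_\pm^3}6\pm y_\pm\Phi_\pm\Big)+W\Gamma,\\
\mathcal G\coloneqq G+\kappa^2\sum_\pm\int_0^{b_\pm}h_\pm\,db_\pm .
\end{gather*}
With partial derivatives taken in the variables $z$, our system is
\begin{equation}\label{eq:system}
\begin{aligned}
W\partial_tp_i+\partial_x\big(\partial_{p_i}\mathcal G\big)&=0,\\
\partial_ta_\pm+\partial_x\big(h_\pm y_\pm+\partial_{y_\pm}\mathcal G\big)&=0,\\
\partial_tb_\pm+\partial_xh_\pm&=0 .
\end{aligned}
\end{equation}
For classical solutions, the middle line is equivalent to
\begin{equation}\label{eq:tracer}
b_\pm\partial_ty_\pm+h_\pm\partial_xy_\pm+\partial_x\big(\partial_{y_\pm}\mathcal G\big)=0 .
\end{equation}

Each component obeys a scalar equation outside a closed set of states:
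\begin{align*}
\mathcal C(p_i)&\coloneqq\supp\Gamma\cup\bigcup_\pm\big(\supp\Phi_\pm\cup\supp\beta(q^\pm)\big),\\
\mathcal C(b_\pm)&\coloneqq\supp\Psi\cup\supp\beta(q^\pm),\\
\mathcal C(y_\pm)&\coloneqq\{y_\pm\ge\tfrac1{16}\}\cup\supp\Phi_\pm .
\end{align*}
Define the mass coordinates by $dm_\pm=b_\pm\,dx-h_\pm\,dt$. Outside the respective sets, and for every $\kappa\geq0$,
\begin{equation}\label{eq:scalar}
\begin{gathered}
\partial_tp_i+(c_i+gp_i)\partial_xp_i=0,\qquad \partial_tb_\pm+(\pm S+\kappa b_\pm)\partial_xb_\pm=0,\\
\partial_ty_\pm+(\pm1+gy_\pm)\partial_{m}y_\pm=0\quad\text{in the variables }(t,m_\pm).
\end{gathered}
\end{equation}
When $\kappa=0$, the last equation holds everywhere outside $\supp\Gamma\cup\supp\Phi_\pm$. We name each characteristic family after its component in \eqref{eq:scalar}.

\subsection{Verification of the hypotheses}

\begin{proposition}\label{prop:hyp}
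If $M$ is large, then \eqref{eq:system} with $\kappa=0$ is strictly hyperbolic on $\overline\V$, with speeds in $(-V,V)$. For all sufficiently small $\kappa>0$, the same holds and \textup{\ref{h1}--\ref{h4}} are satisfied.
\end{proposition}

\begin{proof}
Condition \ref{h1} is clear. The function
\[
\eta\coloneqq\frac W2|p|^2+\sum_\pm\Big(\frac{a_\pm^2}{2b_\pm}+\frac{\kappa^2b_\pm^2}2\Big)
\]
has positive definite Hessian when $\kappa>0$. Using \eqref{eq:tracer} and $\partial_{b_\pm}\mathcal G=\kappa^2h_\pm$, we find
\[
\partial_t\eta+\partial_x\sum_\pm\tfrac12h_\pm y_\pm^2=-z\cdot\partial_x\nabla\mathcal G=-\partial_x(z\cdot\nabla\mathcal G-\mathcal G).
\]
This proves \ref{h4}.

\emph{Step 1: Reduction.} Take $\kappa=0$, and write $w\coloneqq(p_1,p_2,y_+,y_-)$. Then
\[
\mathsf B\,\partial_tw+\mathsf M\,\partial_xw=0,\quad \mathsf B\coloneqq\diag(W,W,b_+,b_-),\quad \mathsf M\coloneqq\Der^2G+\diag(0,0,h_+,h_-).
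\]
No derivative of $b$ appears here. So the speeds of \eqref{eq:system} are $v_\pm$ and the four eigenvalues of $\mathsf Mu=\lambda\mathsf Bu$.

Suppose that $\lambda$ is simple and differs from $v_\pm$. Its full eigenvector $\hat u$ extends $u$ and satisfies $\Der h_\pm\cdot\hat u=\lambda\,\Der b_\pm\cdot\hat u$. We differentiate $\mathsf Mu=\lambda\mathsf Bu$ along $\hat u$ and pair with $u$. The derivatives of $h_\pm$ and $b_\pm$ cancel, leaving
\begin{equation}\label{eq:gnl}
(\Der\lambda\cdot\hat u)\,\langle\mathsf Bu,u\rangle=\Der^3G(u,u,u).
\end{equation}
We show that the six speeds are distinct and that the right side of \eqref{eq:gnl} is nonzero.

\emph{Step 2: States where $v_+\ne S$ or $v_-\ne-S$.} Near such a state, $\Gamma$, $\Psi$, and $\Phi_\pm$ all vanish. Hence $\mathsf M$ is diagonal and the speeds are
\[
v_--\frac{1-gy_-}{b_-}<v_-<-1+gp_1<1+gp_2<v_+<v_++\frac{1+gy_+}{b_+}.
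\]
For the fourth inequality we used $v_+\ge1+g\alpha_++\gamma$, together with $p_2\le\alpha_++3000r\gamma$ on $\supp\beta(q^+)$. The second is similar. The right side of \eqref{eq:gnl} equals $Wg$ or $g$.

\emph{Step 3: The speeds when $v_\pm=\pm S$.} By \eqref{eq:dense}, the off-diagonal entries of the symmetric matrix $\mathsf B^{-1/2}\mathsf M\mathsf B^{-1/2}$ are $O(W^{-1/2})+O((W/M)^{1/2})$. Its diagonal entries are $c_i+o(1)$ and
\[
d_+=S+\frac{1+gy_++W\partial_{y_+}^2\Gamma}{b_+},\qquad d_-=-S-\frac{1-gy_-+\Psi-W\partial_{y_-}^2\Gamma}{b_-}.
\]
For large $\Lambda$ we have $\partial_{y_+}^2\Gamma\ge0$. On $\supp\Gamma$ we have $\Psi=\sqrt M\gg W$. Thus $S<\pm d_\pm<S+3$.

The eigenvalues lie within $o(1)$ of the diagonal entries. Moreover, the largest is at least $d_+>v_+$ and the smallest is at most $d_-<v_-$. So all six speeds are distinct.

\emph{Step 4: Genuine nonlinearity when $v_\pm=\pm S$.} Divide each row of $\mathsf Mu=\lambda\mathsf Bu$ by its weight. The tracers enter the signal rows with coefficients $O(1/W)$, plus a term bounded in terms of $S$ alone on the support of $\omega(y_+)\omega(y_-)$. The other variables enter the tracer rows with coefficients $O(1)$. By \eqref{eq:dense}, these are $O(W/M)$ on $\supp\Gamma$. Outside $\supp\Gamma$, the tracer rows do not couple to each other.

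If $\lambda$ is near $c_i$, normalize $u_{p_i}=1$. The other signal component is $O(1/W)$. The tracer components are $O(1)$, and are $O(W/M)$ on $\supp\Gamma$. Since $\Gamma$ is linear in $p$,
\[
\Der^3G(u,u,u)=Wg(1+o(1))+O(1)>0 .
\]
If $\lambda$ is near $d_\pm$, normalize $u_{y_\pm}=1$. The other tracer component is $O(1/W)$, and is $O(W/M)$ on $\supp\Gamma$. Outside the support of $\omega(y_+)\omega(y_-)$, the signal components are $O(1/W)$. There $\Theta'''\Theta\ge0$ gives
\[
\Der^3G(u,u,u)\ge g(1+o(1))-O(W^{-2})-O(W^2/M)>0 .
\]
On that support, the signal components are bounded in terms of $S$ alone, and $\Theta'''(y_\pm)\Theta(y_\mp)$ is bounded below. So $\Der^3G(u,u,u)\ge W(c_S\Lambda-C_S-o(1))$, which is positive once $\Lambda$ is large.

\emph{Step 5: Positive $\kappa$.} By compactness of $\overline\V$, Steps 2--4 persist for small $\kappa$. It remains to treat the two media. Suppose we keep $\kappa$ in $h_\pm$ but replace $\mathcal G$ by $G$. Then $\partial_{b_\pm}$ is an eigenvector, with eigenvalue $v_\pm+\kappa b_\pm$, and the derivative of this eigenvalue along it equals $\kappa$. Restoring $\mathcal G$ changes the flux by $O(\kappa^2)$ in $C^\infty$, with constants depending on $M$. So the derivative becomes $\kappa+O(\kappa^2)>0$.
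\end{proof}

\section{One generation}\label{sec:generation}

In this section $\kappa=0$. Let $L\coloneqq10V+200$, and put
\[
\mathcal I\coloneqq[-L,L],\qquad \Delta\coloneqq\{0\le t\le3,\ |x|\le L-Vt\}.
\]
The \emph{standard pulses} are
\[
Y_+(x)\coloneqq K_+(x)-K_+(x+\tau_+),\qquad Y_-(x)\coloneqq K_-(-x/\rho)-K_-(-x/\rho+\tau_-),
\]
where $|\rho-1|\le\bar\rho$ and $\tau_\pm\in[25,35]$. The pulse $Y_+$ has positive humps centered at $-2$ and $-22$, and $Y_-$ has one centered at $2\rho$. The negative humps activate no coupling.

Let $\D_0$ be the set of $z\in C^2(\mathcal I)$ such that $p=0$ and $b_\pm=M$ on $\mathcal I$, $y_\pm=0$ for $|x|\ge100$, and
\begin{equation}\label{eq:shape}
\|y_\pm-Y_\pm\|_{C^2(\mathcal I)}\le\mu\quad\text{for some standard pulses }Y_\pm .
\end{equation}

\begin{proposition}\label{prop:model}
The parameters $S,\mu,\delta,r,M$ can be chosen so that the following holds, for some constants $c,C_2>0$ and a compact set $\mathcal K\subset\V$. For each datum in $\D_0$ there are $t_1\in[c,2]$, $x_1\in[-6,-4]$, and $\ell\in[c,\frac1{10}]$ with these properties.
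\begin{enumerate}[label=\textup{(\alph*)}]
\item The solution exists on
\[
\mathcal R\coloneqq\Delta\cap\big(\{t\le t_1\}\cup\{t_1\le t\le t_1+3\ell,\ |x-x_1|\ge100\ell+V(t-t_1)\}\big).
\]
It takes values in $\mathcal K$, and its $C^2$ norm is at most $C_2$.
\item The rescaled state $z(t_1,x_1+\ell\,\cdot)$ lies in $\D_0$, and satisfies \eqref{eq:shape} with $\mu/2$ in place of $\mu$.
\item Consider the backward characteristics from $\{t_1\}\times(x_1+\ell\mathcal I)$. Those of $p_i$ avoid $\mathcal C(p_i)$, and those of $b_\pm$ avoid $\mathcal C(b_\pm)$. Those of $y_\pm$ reach $t=0$ in $\{|x|\ge101\}$, and they avoid $\mathcal C(y_\pm)$ if they end in $\{|x-x_1|\ge99\ell\}$.
\item At each time in $[t_1,t_1+3\ell]$, the tracer $y_\pm$ takes a value above $\frac34$ and a value below $-\frac34$ in $\mathcal R\cap\{\pm(x-x_1)>L\ell\}$. For each family $I$, we have $|l^I\partial_x\psi|>c$ at some point with $t\le t_1-c$.
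\end{enumerate}
\end{proposition}

We treat the crossing, the dilution, and the writing in turn, and then assemble them.

\subsection{Crossing}

\begin{lemma}\label{lem:cross}
Let $S$ be large, then $\mu$ small, then $M$ large. Delete $\Phi_\pm$ and $\beta$ from the system. Then every datum in $\D_0$ yields a solution on $\Delta$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $b_+=M$, $b_-=M+O(\sqrt M)$, and $|y_\pm-Y_\pm(x\mp St)|\le\frac1{100}$. Outside the strip $|x\mp St|\le101$, we have $y_\pm=0$ and $b_\pm=M$. Both tracers are at least $\frac18$ only where $t\le20/S$ and $x$ is within $1.2$ of $0$ or $-10$.
\item We have $|p_i|\le\bar p-\frac12$, and $\|p\|_{C^2}$ is bounded in terms of $S$.
\item There are points $\mathsf A_+,\mathsf B_+$ where $p=(\alpha_+,\alpha_+)$ and a point $\mathsf A_-$ where $p=(\alpha_-,\alpha_-)$. They satisfy $\xi(1)/2\le t(\mathsf B_+)\le\frac54$ and
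\begin{gather*}
|x(\mathsf A_\pm)|\le\tfrac1{10},\qquad |x(\mathsf B_+)+10|\le\tfrac1{10},\\
\big|t(\mathsf A_+)-t(\mathsf B_+)+\tfrac{10}S\big|\le\tfrac1{2S},\qquad |t(\mathsf A_-)-t(\mathsf B_+)|\le\tfrac1{2S}.
\end{gather*}
Up to time $\bar t\coloneqq t(\mathsf B_+)+7/S$, the signal $p$ is within $O(r)$ of either value only within distance $O(r)$ of these points.
\item At the three points, the six slopes $\sigma_1\coloneqq\partial_xp_1$ and $\sigma_2\coloneqq-\partial_xp_2$ lie in $[\sigma(1)/2,2\sigma(1)]$. The ratio of any two is within $\bar\rho/2$ of $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: The limit system.} Consider
\begin{equation}\label{eq:limit1}
(\partial_t\pm S\partial_x)y_\pm=0,\qquad (\partial_t+c_i\partial_x)p_i=c_iS\,\partial_x\big[\omega(y_+)\omega(y_-)\big],
\end{equation}
with $y_\pm=Y_\pm$ and $p=0$ initially. The source is supported near two crossings. These are centered at
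\[
E_{\mathsf A}=\big((1+\rho)/S,\ \rho-1\big),\qquad E_{\mathsf B}=E_{\mathsf A}+(10/S,-10),
\]
and they are exact translates of each other. Each lasts a time $O(1/S)$. We let $\bar p$ be one more than the supremum of $|p_i|$ over all standard pulses.

Use coordinates centered at one crossing, and integrate along characteristics. During the crossing, $p_1+p_2=O(1/S)$. After it, \eqref{eq:P} gives
\[
p_1=-P_\rho(x+t)+O(1/S),\qquad p_2=P_\rho(x-t)+O(1/S)\qquad\text{in }C^2 .
\]
So both signals can be near $\alpha_+$ only if $|x|\le t-\xi(\rho)$, up to a small error. They first reach this level together at a point $(\xi(\rho),0)+O(1/S)$. Near that point, $p$ is a diffeomorphism, and both slopes are $\sigma(\rho)+O(1/S)$. Consequently $p$ reaches $(\alpha_-,\alpha_-)$ later by the time
\[
\frac{10\,\sigma(1)}{S\,\sigma(\rho)}+O(S^{-2}).
\]
The two crossings thus produce four points $\mathsf A_\pm,\mathsf B_\pm$. The point $\mathsf B_-$ occurs after $\bar t$. For large $S$, the other three satisfy (c) and (d) with room to spare.

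\emph{Step 2: An auxiliary system.} Now let $M$ be finite, and temporarily replace $\Psi$ by $\sqrt M\chi(y_+)$. We have $b_+\equiv M$. Where $\chi'(y_+)\ne0$, the tracer $y_+$ is simply transported with speed $S+(1+gy_+)/M$. Hence $b_-=B(y_+)$ solves its equation exactly, where
\[
\big(2S+(1+gy)/M\big)B'(y)=-\sqrt M\chi'(y),\qquad B(0)=M .
\]
This leaves a closed system for $(p,y)$. As $M\to\infty$, it converges in $C^\infty$ to \eqref{eq:limit1}, because $g$, $W/M$, and $M^{-1/2}$ tend to zero.

The limit is strictly hyperbolic, and the standard pulses form a compact family. By Lemma~\ref{lem:classical}(ii), for small $\mu$ and large $M$ the auxiliary solution is as close as we like in $C^2$ to that of Step 1. This gives (b), (c), and (d) for the auxiliary solution.

\emph{Step 3: The true $\Psi$.} Keep $p$ and $y_+$ from Step 2. Solve the true equations for $(b_-,y_-)$ with $\Gamma$ omitted, as follows. Set $y_-=\mathcal Y(t,m)$, where $\mathcal Y$ solves the last equation in \eqref{eq:scalar}. It is $C^2$ for $t\le3$, and $\partial_m\mathcal Y=O(1/M)$. The mass coordinate solves the ordinary differential equation
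\[
(\partial_t-S\partial_x)m=\sqrt M\,\chi(y_+)\,\chi(\mathcal Y(t,m)).
\]
So $b_-=\partial_xm$ is $C^1$ and equals $M+O(\sqrt M)$.

Consider the two bands where $0.2\le Y_-(x+St)\le0.24$. There $\frac3{16}<y_-<\frac14$, so this solution and the auxiliary one satisfy the same $2\times2$ system for $(b_-,y_-)$, with the same data. Both of its speeds are $-S+o(1)$. The two solutions therefore agree on slightly narrower bands.

We use the auxiliary solution between the bands and the new one outside them. Outside, $y_-<\frac14$, so $\Gamma$ vanishes. The result is thus a $C^1$ solution of the true equations. It satisfies (a) and stays in $\V$, so it is $C^2$ by Lemma~\ref{lem:classical}(i).
\end{proof}

\subsection{Dilution}
We next work near $\mathsf A_+$ or $\mathsf B_+$. The analysis near $\mathsf A_-$ is the mirror image, with the roles of $p_1$ and $p_2$ exchanged. Move the point to the origin, magnify spacetime by $1/r$, and write $q,b,y,v$ for $q^+,b_+,y_+,v_+$.

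For large $S$, the strips in Lemma~\ref{lem:cross}(a) are far away. So $y_-=0$ and $b_-=M$ here, and the incoming state has $y=0$ and $b=M$. On any fixed trapezoid, the incoming $q$ is within $O(r)+o(1)$ in $C^2$ of
\begin{equation}\label{eq:affine}
\bar q\coloneqq\big(\sigma_1(t+x),\ \sigma_2(t-x)\big).
\end{equation}
A \emph{path} is an integral curve of $\partial_t+v\partial_x$.

\begin{lemma}\label{lem:dilute}
Suppose $\partial_xq_i$ is within one percent of $\partial_x\bar q_i$, and $M$ is large.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $1-o(1)\le b\le SM^2$.
\item Every path that crosses $q_2=0$ with $1\le q_1\le1000$ leaves with the same density $b_h=1+o(1)$. The constant $b_h$ does not depend on $q$.
\item Every path to the right of these either leaves with $b\le2M$ or misses $\supp\beta$. The paths in \textup{(b)}, and those to their right that meet $\supp\beta$, carry total mass $O(1)$.
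\end{enumerate}
\end{lemma}

\begin{proof}
On $\supp\beta$, each signal is transported with speed $\lambda_i=c_i+gp_i$, and $v>\lambda_2>\lambda_1$. Along a path, $dq_i=(v-\lambda_i)\partial_xq_i\,dt$. So $q_1$ increases, $q_2$ decreases, and
\begin{equation}\label{eq:logb}
d\log b=-\partial_xv\,dt=-\frac{\partial_{q_1}v\,dq_1}{v-\lambda_1}-\frac{\partial_{q_2}v\,dq_2}{v-\lambda_2}.
\end{equation}
Equivalently,
\[
d\log\big[b(v-\lambda_1)\big]=-\Big(\frac1{v-\lambda_2}-\frac1{v-\lambda_1}\Big)\partial_{q_2}v\,dq_2-\frac{d\lambda_1}{v-\lambda_1}.
\]
The last term integrates to $o(1)$. In the first term we may replace $\lambda_1$ by $-1$ and $\lambda_2$ by $1+g\alpha_+$, at a total cost of $o(1)$. Indeed, $\lambda_2$ differs from this constant by $o(\gamma)$ on $\supp\beta$.

The first term is nonnegative while $\beta_2$ increases along the path, and nonpositive while $\beta_2$ decreases. The bracket is a positive decreasing function of $v$. So each of these two contributions is largest in size when $\beta_1=1$, and its size is then
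\[
\log\frac{S-1}{\gamma}-\log\frac{S+1}2+o(1)=\log M+o(1).
\]
This proves (a). It also shows that a path that misses the region $q_2\ge2000\gamma$ of $\supp\beta$ leaves with $b\le(1+o(1))M$.

Along any path, $|dq_2/dq_1|\le2$. This quantity is at least $\gamma/3$, and where $\beta=1$ it is at most $\gamma$. Trace a path from (b) backward. It crosses the wall $0\le q_2\le M^{-2}$ while $q_1$ changes by $o(1)$. It then stays in $\{\beta=1\}$ until it crosses the wall $0\le q_1\le M^{-2}$, with $\gamma/4\le q_2\le1001\gamma$.

In each wall, the form \eqref{eq:logb} depends on only one of the variables. Its integral is thus the same for all these paths and all $q$. The computation above gives $b_h=1+o(1)$.

Finally, the paths counted in (c) cross $q_1=0$ with $0\le q_2\le1001\gamma$, where the density is $M$. They carry mass $O(M\gamma)=O(1)$.
\end{proof}

We call the region filled by the paths in (b), after they leave $\supp\beta$, the \emph{hole}. Its right side faces undisturbed medium, and all other disturbed paths lie to its left.

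\subsection{Writing}
We remain in magnified coordinates, and let $m$ denote the magnified mass coordinate.

\begin{lemma}\label{lem:write}
Let $\mu'>0$. Take $\delta$ small, then $r$ small, then $M$ large. Then the solution exists through the patch, $q$ stays within $\mu'$ of $\bar q$ in $C^2$, and Lemma~\textup{\ref{lem:dilute}} applies. We have $-\frac S2-3\le y\le\frac{11}{10}$. After the patch, $y$ is within $\mu'$ in $C^2$ of $K_+(s)-K_+(s+\tau)$, as a function of
\[
s\coloneqq\frac{2\sigma_2}{S+2}\,(m-t)+\mathrm{const},\qquad\text{where}\quad \tau\coloneqq\frac{30\,S\sigma_2}{(S+2)\sigma_1}\in[26,34].
\]
The $y$-characteristics with $s\notin[-60,2]$ miss $\supp\Phi_+$.
\end{lemma}

\begin{proof}
First solve the equations for $(q,y)$ with $b$ replaced by $b_h$ and $v$ by $S$:
\begin{align*}
\partial_tq_i+(c_i+gp_i)\partial_xq_i&=-\frac1{Wr^2}\,\partial_x\big(y\,\partial_{q_i}\Phi_+\big),\\
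b_h(\partial_ty+S\partial_xy)+(1+gy)\partial_xy&=-\partial_x\Phi_+ .
\end{align*}
As $M\to\infty$, this converges to a triangular system with speeds $-1$, $1$, and $S+1$. For that system, take $q=\bar q$. Along a $y$-characteristic, $\partial_xq_1\,dt=dq_1/(S+2)$ and $\partial_xq_2\,dt=dq_2/S$. Therefore
\[
y=-\frac{\Phi_+}S+\frac2{S(S+2)}\int\partial_{q_1}\Phi_+\,dq_1 .
\]
This lies between $-\frac S2-2$ and $1$.

Let $s$ be the value of $-200-q_2$ where the characteristic meets $q_1=500$. It is an affine function of $x-(S+1)t$ with slope $2\sigma_2/(S+2)$. Past the support of $\Phi_+$,
\[
y=\int H'(q_1)\,K_+\big(s+\tfrac\tau{30}(q_1-500)\big)\,dq_1 .
\]
As $\delta\to0$, this tends to $K_+(s)-K_+(s+\tau)$ in $C^2$. Only characteristics with $s\in[-59,1]$ meet $\supp\Phi_+$.

Fix $\delta$. The slopes range over a compact set, so Lemma~\ref{lem:classical}(ii) transfers these statements to the system above, for small $r$ and large $M$.

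Now compute the true $b$ from this $q$ by Lemma~\ref{lem:dilute}. Paths in the hole have speed $S$. So, up to small errors, the hole is the region
\[
q_2<0,\qquad 1\le q_1+\frac{(S+1)\sigma_1}{(S-1)\sigma_2}\,q_2\le1000 .
\]
On $\supp\Phi_+$ we have $499\le q_1\le531$ and $-199\le q_2\le-177$, so this set lies well inside the hole. Thus $b=b_h$ and $v=S$ wherever the writing term acts.

Elsewhere, $q$ does not feel $b$ or $y$, and the equation for $y$ in the variables $(t,m)$ does not involve $b$. We obtain the true solution by expressing $y$ in terms of $(t,m)$ and inserting the true mass coordinate.
\end{proof}

\subsection{Compression}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
We return to the original coordinates. Apply Lemma~\ref{lem:cross}, and then Lemma~\ref{lem:write} at $\mathsf A_+$, $\mathsf B_+$, and $\mathsf A_-$, with $\mu'\ll\mu$.

The three patches do not affect one another. The writing at $\mathsf A_+$ perturbs only those signal characteristics whose level is within $O(r)$ of $\alpha_+$, and these miss $\mathsf A_-$. The signals from $E_{\mathsf A}$ and $E_{\mathsf B}$ have disjoint supports. The media reach the three points along different paths. All perturbations of $p$ are small in $C^1$, so no other patch is visited before $\bar t$.

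Between the interactions, the densities are transported with constant velocity. The signals and tracers obey \eqref{eq:scalar}, and they do not steepen appreciably because $g/r\to0$.

\emph{The new pulses.} Consider the pulse written at $\mathsf B_+$. Normalize $m_+$ to vanish on the rightmost path that meets $\supp\beta$ there. To the right of this path the medium is at rest with density $M$, at least near the path. By Lemma~\ref{lem:dilute}(c), the pulse starts in $|m_+|=O(r)$. It then moves with speed $1+O(g)$ in $m_+$, so after a time $O(r)$ it lies entirely in the medium at rest.

There, a unit of $s$ has length
\[
\ell_+=\frac{(S+2)\,r}{2\sigma_2(\mathsf B_+)\,M}.
\]
The pulse travels within $O(r)$ of the line of speed $S$ through $\mathsf B_+$. In the same way, the pulse written at $\mathsf A_-$ has unit length $\ell_-=(S+2)r/(2\sigma_1(\mathsf A_-)M)$ and travels left.

Let $(t_1,x_1)$ be the point where the two curves $s=0$ meet, and put $\ell\coloneqq\ell_+$. By Lemma~\ref{lem:cross}(c), $|x_1+5|\le\frac12$. Both pulses have traveled for a time between $4/S$ and $6/S$, and $t_1+3\ell<\bar t$.

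Each pulse is then at mass distance at least $3/S$ from its hole. The interval $\mathcal J\coloneqq x_1+\ell\mathcal I$ has mass $O(r)$. For small $r$, it therefore meets no disturbed path, and $b_\pm=M$ on it. The new ratio $\rho=\ell_-/\ell_+$ is admissible by Lemma~\ref{lem:cross}(d). So Lemma~\ref{lem:write} gives \eqref{eq:shape} with $\mu/2$.

\emph{Characteristics.} The backward signal characteristics from $\mathcal J$ stay within distance $2$ of $x=-5$. They miss the crossings and the patches.

The backward characteristics of $b_\pm$ pass beside the patches at $\mathsf B_+$ and $\mathsf A_-$, respectively, but miss $\supp\beta(q^\pm)$. For $t\le20/S$ they lie in $\{|x|\ge102\}$, because $S\xi(1)$ is large. So they also miss $\supp\Psi$.

The backward tracer characteristics traverse mass at most $2$, so they reach $t=0$ within $O(1/M)$ of these paths. By Lemma~\ref{lem:write}, those that end in $|x-x_1|\ge99\ell$ miss $\supp\Phi_\pm$, and they carry the value $0$. This proves (c), and completes (b).

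\emph{The range.} The pulse and hole made at $\mathsf A_+$ move to the right and meet no disturbance of $(b_-,y_-)$. The holes made at $\mathsf B_+$ and $\mathsf A_-$ trail behind their pulses, on opposite sides of $\mathcal J$. Hence on $\mathcal R$, wherever one medium has been disturbed by $\beta$, the other medium has density $M$ and its tracer vanishes.

Wherever $y_\pm\ne0$, Lemmas~\ref{lem:cross}--\ref{lem:write} give $b_\pm\le2M$ and $y_\pm\le\frac{11}{10}$, while $b_\mp\ge\frac9{10}M$. Together with Lemma~\ref{lem:dilute}(a), this shows that the inequalities in \eqref{eq:V} hold with a uniform margin.

After $t_1$, the two new pulses lie outside $\mathcal R$, and no further coupling is activated in $\mathcal R$. All of our formulas give $C^1$ bounds that are uniform on $\D_0$ for fixed $M$. Lemma~\ref{lem:classical}(i) now yields (a).

Finally, the old pulses remain near $x=\pm St$, which gives the first part of (d). For the second part, we use points where no coupling is active, so that the left eigenvectors are coordinate covectors in $z$. For the tracers, take the humps at $t=0$. For the signals, take points shortly before $\mathsf A_+$. For the media, take points just after the patches, where the density passes from $b_h$ to $M$.
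\end{proof}

\section{Nonlinear closure}\label{sec:closure}

We now fix $S,\mu,\delta,r,M$ as in Propositions~\ref{prop:hyp} and \ref{prop:model}. Let $\D_\varepsilon$ be the set of smooth $z$ on $\mathcal I$ that satisfy \eqref{eq:shape}, $\|y_\pm\|_{C^3(\mathcal I)}\le R$, and
\begin{equation}\label{eq:stray}
\|p_i\|_{C^3(\mathcal I)}\le\varepsilon,\qquad\|b_\pm-M\|_{C^3(\mathcal I)}\le\varepsilon,\qquad\|y_\pm\|_{C^3(\mathcal I\cap\{|x|\ge100\})}\le\varepsilon .
\end{equation}

\begin{proposition}\label{prop:closure}
There is $R$ such that the following holds for all sufficiently small $\kappa,\varepsilon>0$. For each datum in $\D_\varepsilon$ there are $t_1,x_1,\ell$ as in Proposition~\textup{\ref{prop:model}} for which its parts \textup{(a)} and \textup{(d)} hold for \eqref{eq:system}, with $C_2+1$ in place of $C_2$ and a slightly larger $\mathcal K$. Moreover,
\[
z(t_1,x_1+\ell\,\cdot)\in\D_\varepsilon .
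\]
\end{proposition}

\begin{proof}
Let $C_3$ be a constant for Lemma~\ref{lem:classical}(iii), valid for all small $\kappa$ and all solutions with values near $\mathcal K$ and $C^2$ norm at most $C_2+1$. It does not depend on $R$. Choose $R\ge10C_3$, larger also than one plus the $C^3$ norms of the standard pulses.

Suppose the claim fails along sequences $\kappa_n,\varepsilon_n\to0$ and $z_n\in\D_{\varepsilon_n}$. The data are bounded in $C^3$, so a subsequence converges in $C^2$ to an element of $\D_0$. Take $t_1,x_1,\ell$ for this limit.

The region $\mathcal R$ is a union of three trapezoids. By Lemma~\ref{lem:classical}(ii), the solutions exist on $\mathcal R$ for large $n$ and converge in $C^2$. Their characteristics converge uniformly. So for large $n$, parts (a) and (d) of Proposition~\ref{prop:model} hold, and the rescaled data satisfy \eqref{eq:shape}. Compact families of characteristics that avoid a closed set continue to avoid it. Hence (c) holds as well, with $101$ replaced by $100$.

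We next check \eqref{eq:stray}. By (c), each quantity in \eqref{eq:stray} at time $t_1$ is obtained by solving one of the scalar equations \eqref{eq:scalar}. Its data come from a region where \eqref{eq:stray} holds. These equations transport values exactly, so the bound $\varepsilon_n$ on the values is preserved.

For small $\varepsilon_n$, derivatives of orders $1$ to $3$ grow by at most a factor of $2$. For the tracers, we use here that the density is within $2\varepsilon_n$ of $M$ in $C^3$ at both ends of the characteristics. This lets us pass to the mass coordinate and back. Rescaling multiplies each of these derivatives by at most $\ell\le\frac1{10}$. So \eqref{eq:stray} holds for the rescaled data.

It remains to bound $\partial_x^3y_\pm$. At time $t_1$, no coupling is active on $x_1+\ell\mathcal I$. So $\partial_x^3y_\pm$ is the corresponding quantity $\zeta_I$ of Lemma~\ref{lem:classical}(iii), written in the variables $z$. By (c), its characteristics begin in $|x|\ge100$, where $|\zeta_I|\le1$. Thus $|\partial_x^3y_\pm|\le2C_3\le R$, and rescaling only improves this.

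The claim therefore holds for large $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\kappa$ and $\varepsilon$ so small that Propositions~\ref{prop:hyp} and \ref{prop:closure} apply. Let $\psi_\circ$ be given by $p=0$, $b_\pm=M$, and $y_\pm=Y_\pm$, with $\rho=1$ and $\tau_\pm=30$. For small $\varepsilon_*$, the restriction of $\mathring\psi$ to $\mathcal I$ lies in $\D_\varepsilon$. On $|x|\ge100$, the datum is $C^3$-close to the rest state. So \eqref{eq:scalar} gives a smooth solution on $\{t\le3,\ |x|\ge100+Vt\}$.

The system is invariant under translations and dilations of spacetime, so we can iterate Proposition~\ref{prop:closure}. We obtain points $(t_n,x_n)$ and scales $\ell_n$, beginning with $(t_0,x_0)=(0,0)$ and $\ell_0=1$, such that
\[
c\le\frac{\ell_{n+1}}{\ell_n}\le\frac1{10},\qquad c\,\ell_n\le t_{n+1}-t_n\le2\ell_n,\qquad |x_{n+1}-x_n|\le6\ell_n .
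\]
Hence $(t_n,x_n)$ converges to a point $(t_*,x_*)$, and $c\,\ell_n\le t_*-t_n\le3\ell_n$.

Let $\Delta_n$ and $\mathcal R_n$ be the corresponding copies of $\Delta$ and $\mathcal R$. Since $L\ge100+6V$,
\[
\Delta_n\cap\{t\le t_*\}\subset\mathcal R_n\cup\Delta_{n+1},
\]
and the sets overlap. The solutions agree on the overlaps by uniqueness, and $\Delta_n$ shrinks to $(t_*,x_*)$. We obtain a solution that is smooth on $([0,t_*]\times\R)\setminus\{(t_*,x_*)\}$ and takes values in a compact subset of $\V$.

On $\mathcal R_n$ we have $|\partial_x\psi|\le C/\ell_n$, and every point is within $C\ell_n$ of $(t_*,x_*)$. This gives the upper bound in (i). The lower bound follows from the second part of Proposition~\ref{prop:model}(d).

Let $t\in[t_{n+1},t_{n+2})$, so that $n\asymp\log\frac1{t_*-t}$. Each region $\mathcal R_j$ with $j\le n+1$ contributes at most $C$ to the variation at time $t$. By the first part of (d), each $j\le n$ contributes at least $\frac32$ to the variation of $y_+$, in $\mathcal R_j\setminus\Delta_{j+1}$. These contributions come from disjoint intervals, and all but boundedly many lie within distance $1$ of $x_*$. Since $y_+$ is a Lipschitz function of $\psi$, (ii) follows.

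At time $t_*$, the same statement gives points tending to $x_*$ from the right at which $y_+>\frac34$, and others at which $y_+<-\frac34$. The tracer $y_-$ behaves in the same way on the left. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:generic}--\ref{cor:viscous}]
By Theorem~\ref{thm:main}(i), every family blows up. The expansion (H6) of \cite{ACG2} implies that $\psi$ is continuous at the singular point, which contradicts (iii). This proves Corollary~\ref{cor:generic}.

For Corollary~\ref{cor:BV}, we use weak-strong uniqueness \cite[Chapter~5]{Dafermos}. For a system with a strictly convex entropy, this states that an entropy solution with values in a compact convex set of states coincides with any Lipschitz solution that has the same data and takes values in that set. By \ref{h1} and \ref{h4}, it applies on $[0,t]$ for each $t<t_*$. The corollary then follows from (ii).

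Finally, a classical viscous solution is continuous at $(t_*,x_*)$. The proof of (iii) shows that the oscillation of $\psi$ in every neighborhood of that point exceeds a fixed positive constant. This proves Corollary~\ref{cor:viscous}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG1} J. Anderson, S. Chaturvedi, and C. Graham, \emph{Shock formation in 1D conservation laws I: Inviscid structure}, arXiv:2506.17148.

\bibitem{ACG2} J. Anderson, S. Chaturvedi, and C. Graham, \emph{Shock formation in 1D conservation laws II: Vanishing viscosity}, arXiv:2506.17156.

\bibitem{BaiJen} P. Baiti and H. K. Jenssen, \emph{Blowup in $L^\infty$ for a class of genuinely nonlinear hyperbolic systems of conservation laws}, Discrete Contin. Dynam. Systems 7 (2001).

\bibitem{Bressan} A. Bressan, \emph{One dimensional hyperbolic conservation laws: past and future}, J. Hyperbolic Differ. Equ. 21 (2024).

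\bibitem{BCS} A. Bressan, L. Caravenna, and W. Shen, \emph{Local asymptotic patterns for viscous approximations of conservation laws}, arXiv:2605.00189.

\bibitem{BCZ} A. Bressan, G. Chen, and Q. Zhang, \emph{On finite time BV blow-up for the p-system}, Comm. Partial Differential Equations 43 (2018).

\bibitem{CarSpi} L. Caravenna and L. V. Spinolo, \emph{Schaeffer's regularity theorem for scalar conservation laws does not extend to systems}, Indiana Univ. Math. J. 66 (2017).

\bibitem{CG} S. Chaturvedi and C. Graham, \emph{The inviscid limit of viscous Burgers at nondegenerate shock formation}, Ann. PDE 9 (2023).

\bibitem{Dafermos} C. M. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{DingYin} M. Ding and H. Yin, \emph{Formation and construction of a shock wave for one dimensional $n\times n$ strictly hyperbolic conservation laws with small smooth initial data}, arXiv:2212.05460.

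\bibitem{Glimm} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965).

\bibitem{Godunov} S. K. Godunov, \emph{An interesting class of quasilinear systems}, Dokl. Akad. Nauk SSSR 139 (1961).

\bibitem{Jenssen} H. K. Jenssen, \emph{Blowup for systems of conservation laws}, SIAM J. Math. Anal. 31 (2000).

\bibitem{JenYou} H. K. Jenssen and R. Young, \emph{Gradient driven and singular flux blowup of smooth solutions to hyperbolic systems of conservation laws}, J. Hyperbolic Differ. Equ. 1 (2004).

\bibitem{John} F. John, \emph{Formation of singularities in one-dimensional nonlinear wave propagation}, Comm. Pure Appl. Math. 27 (1974).

\bibitem{JMR} J.-L. Joly, G. M\'etivier, and J. Rauch, \emph{A nonlinear instability for $3\times3$ systems of conservation laws}, Comm. Math. Phys. 162 (1994).

\bibitem{Krupa} S. G. Krupa, \emph{Finite time BV blowup for Liu-admissible solutions to $p$-system via computer-assisted proof}, arXiv:2403.07784.

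\bibitem{Lax} P. D. Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. 5 (1964).

\bibitem{LiYu} T.-T. Li and W.-C. Yu, \emph{Boundary Value Problems for Quasilinear Hyperbolic Systems}, Duke University Mathematics Series V, 1985.

\bibitem{Schaeffer} D. G. Schaeffer, \emph{A regularity theorem for conservation laws}, Adv. Math. 11 (1973).

\bibitem{Tao} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier--Stokes equation}, J. Amer. Math. Soc. 29 (2016).

\bibitem{WYZ} C. Wang, Y. Yang, and Z. Zhang, \emph{The inviscid limit of viscous Burgers through shock formation and development}, arXiv:2610.16420.

\bibitem{YinZhu} H. Yin and W. Zhu, \emph{Formation and construction of large variational shock waves for 1-D $n\times n$ quasilinear hyperbolic conservation systems}, arXiv:2506.19313.

\bibitem{Young} R. Young, \emph{Exact solutions to degenerate conservation laws}, SIAM J. Math. Anal. 30 (1999).

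\end{thebibliography}

\end{document}
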